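# The sharp arithmetic transition at every phase for $C^2$ cosine-type quasiperiodic Schrödinger operators

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $v\in C^2(\mathbb T,\mathbb R)$ be of *cosine type*: it has exactly two critical points, both nondegenerate. We do not assume that $v$ is even. For irrational $\alpha$ consider
$$(H_\theta u)(j)=u(j+1)+u(j-1)+\lambda v(\theta+j\alpha)u(j).$$
Let $\Sigma$ be the spectrum, $L(E)$ the Lyapunov exponent and $N(E)$ the integrated density of states. Write $\|y\|=\operatorname{dist}(y,\mathbb Z)$, let $q_h$ be the continued fraction denominators of $\alpha$, and put
$$\beta=\limsup_{h\to\infty}\frac{\log q_{h+1}}{q_h},\qquad \delta(y)=\limsup_{|p|\to\infty}\frac{-\log\|y+p\alpha\|}{|p|}.$$
For a nonzero solution of $H_\theta u=Eu$ put
$$\Phi(j)=\big(|u(j)|^2+|u(j-1)|^2\big)^{1/2},\qquad \gamma(u)=\liminf_{|j|\to\infty}\frac{-\log\Phi(j)}{|j|}.$$
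Call $u$ *tempered* if $\gamma(u)\ge0$. Anderson localization (AL) means pure point spectrum with exponentially decaying eigenfunctions.

### Previous results

For Diophantine $\alpha$ and large $\lambda$, AL for almost every phase goes back to Sinai [S] and, for even $v$, to Fröhlich–Spencer–Wittwer [FSW]. Forman–VandenBoom [FV] proved it without evenness. Cao–Shi–Zhang extended this to $\mathbb Z^d$ [CSZ2] and to general analytic potentials [CSZ3].

For even $v$ and Diophantine $\alpha$, Ge–You–Zhao [GYZ] proved AL at large coupling whenever $\|2\theta+p\alpha\|$ has a polynomial lower bound. Their decay rate is at least $(1-\epsilon)\log\lambda$. An arithmetic theorem on $\mathbb Z^d$ is in [CSZ1].

For the almost Mathieu operator with Diophantine frequency, Jitomirskaya–Liu [JL] proved the sharp transition at $L=\delta(2\theta)$, with decay rate $L-\delta(2\theta)$. Sharpening [JS], they also excluded eigenvalues where $L(E)<\delta(2\theta)$ for even Lipschitz potentials. They conjectured that their picture holds for even analytic potentials and almost every frequency.

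For analytic type I operators, see [HS] for localization in the even case and [GJ] for the transition in frequency. The Lyapunov exponent of $C^2$ cosine-type operators with Liouville frequencies is studied in [LWY].

### Results

**Theorem.** There is an absolute constant $C_0$ with the following property. Let $v$ be of cosine type, $\beta<\infty$ and $\lambda>\lambda_0(\alpha,v)$. Then $L\ge\frac12\log\lambda$ on $\Sigma$. Let $\theta\in\mathbb T$ and $E\in\Sigma$ be arbitrary, and put
$$\delta=\delta(N(E)).$$
If $v$ is even, one may instead put $\delta=\delta(2\theta)$.

**(a)** Every nonzero tempered solution of $H_\theta u=Eu$ satisfies
$$\big|\gamma(u)-\max\{L(E)-\delta,0\}\big|\le C_0\beta .$$

**(b)** If $\delta>L(E)+C_0\beta$, then $E$ is not an eigenvalue of $H_\theta$.

**(c)** The set of phases for which AL fails has Hausdorff dimension at most $C_0\beta/\log\lambda$.

**Corollary.** Let $\beta=0$ and $\lambda>\lambda_0$. For every $\theta$:

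- On $\{E\in\Sigma:\delta(N(E))<L(E)\}$, the operator $H_\theta$ is pure point, and its eigenfunctions have decay rate exactly $L(E)-\delta(N(E))$.
- On $\{E\in\Sigma:\delta(N(E))>L(E)\}$, it is purely singular continuous.

For even $v$ the same holds with $\delta(2\theta)$ in place of $\delta(N(E))$. For every $v$ of cosine type, AL holds outside a set of phases of Hausdorff dimension zero.

Indeed, spectrally almost every $E$ has a polynomially bounded solution (Schnol's theorem). Positivity of $L$ excludes absolutely continuous spectrum at every phase, by the Ishii–Pastur theorem and [LS].

The main theorem of [GYZ] is contained in the case $v$ even, $\beta=\delta(2\theta)=0$. To my knowledge, the following are new for this class:

1. localization up to the sharp phase threshold, with the exact decay rate;
2. a sharp arithmetic criterion that needs no symmetry and holds at every phase;
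3. localization for all frequencies with $\beta<\infty$, together with the dimension bound.

The result is perturbative and one-dimensional. It does not determine the spectral type where $|\delta-L|\le C_0\beta$. Part (b) with $\delta=\delta(2\theta)$ is already in [JL].

### Method

At fixed energy we follow two critical phases $c^\pm$ through an induction, in the tradition of [FSW, Y, B, WZ]. We show that $c^+-c^-=N(E)$. For the almost Mathieu operator this relation is familiar from Aubry duality; see [GWX] for spectral gaps in the $C^2$ class. We then compute the ratio of the heights of two resonant peaks of a solution. The two-peak picture comes from [JL].

The proof of the Theorem uses only textbook facts and Furman's uniform bound [F]: for every $\eta>0$, all $n$-step transfer matrices have norm at most $C_{E,\eta}e^{(L+\eta)n}$.

Throughout, $E\in\Sigma$ is fixed, $L=L(E)$, $\lambda$ is large in terms of $\alpha$ and $v$, and $C$ denotes absolute constants. Constants in $O(\cdot)$ may depend on $v$.

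## 2. Determinants

For an integer interval $I=[a,b]$, let $H_I(x)$ be the Dirichlet restriction of $H_x$. Let $P_I=\det(E-H_I)$, let $\nu_I$ be the number of eigenvalues of $H_I$ below $E$, and let $T_I$ be the transfer matrix across $I$. Then $|P_I|\le\|T_I\|\le\lambda^{2|I|}$. Put
$$t_I=1/P_I,\qquad l_I=P_{[a+1,b]}/P_I,\qquad r_I=P_{[a,b-1]}/P_I,$$
with $P=t=1$ and $l=r=0$ for the empty interval. The usual formula for the entries of $T_I$, together with $\det T_I=1$, gives
$$t_IT_I=\binom1{r_I}(1,-l_I)+t_I^2e_2e_2^{\top}.\tag{2.1}$$
Solutions satisfy the Poisson formula
$$P_Iu(j)=P_{[j+1,b]}u(a-1)+P_{[a,j-1]}u(b+1),\qquad j\in I.\tag{2.2}$$

Put $s=E/\lambda$, $f'=\partial_xf$ and $\dot f=\partial_sf$. At a given point define
$$|f|_*=\sum_{i+j\le2}\frac{|\partial_x^i\partial_s^jf|}{i!\,j!}.$$
For matrices, sum over the entries. This norm on 2-jets is submultiplicative, and $|1/f|_*\le3|f|_*^2/|f|^3$.

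Call $I$ *good* at $x$ if $P_I\neq0$ and both $|l_I|_*+|t_I|_*$ and $|r_I|_*+|t_I|_*$ are at most $\frac12$. We write $IJ$ for the union of adjacent intervals, with $I$ on the left.

**Lemma 1.** If $I$ and $J$ are good, so is $IJ$. Moreover $\nu_{IJ}=\nu_I+\nu_J$ and
$$|t_{IJ}|_*\le\tfrac43|t_I|_*|t_J|_*,\quad |P_{IJ}|\ge\tfrac34|P_IP_J|,\quad |l_{IJ}-l_I|_*\le|t_I|_*^2,\quad |r_{IJ}-r_J|_*\le|t_J|_*^2.$$

*Proof.* Let $D=(1-r_Il_J)^{-1}$, so $|D|_*\le\frac43$. By (2.1),
$$t_{IJ}=t_It_JD,\qquad l_{IJ}=l_I+t_I^2l_JD,\qquad r_{IJ}=r_J+t_J^2r_ID.$$
These give goodness and the inequalities. If the bond between $I$ and $J$ is multiplied by $z\in[0,1]$, the determinant becomes $P_IP_J(1-z^2r_Il_J)\ne0$. So no eigenvalue crosses $E$ as $z$ varies. ∎

A *well* $(I,K,J,\omega)$ consists of a *core* $K$, adjacent good or empty *buffers* $I,J$, and a nonvanishing $C^2$ weight $\omega(x,s)$. Its *support* is $\Lambda=IKJ$ and its *function* is
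$$f=\omega t_It_JP_\Lambda=(1,-l_J)\,\omega T_K\binom1{r_I}.$$
Put $g^R=e_2^\top\omega T_K\binom1{r_I}$ and $g^L=-(1,-l_J)\omega T_Ke_2$. The norms $|\cdot|_*$ of $f,g^L,g^R$ are at most $|\omega T_K|_*$. By (2.1),
$$t_\Lambda=\omega t_It_J/f,\qquad l_\Lambda=l_I+t_I^2g^L/f,\qquad r_\Lambda=r_J+t_J^2g^R/f.\tag{2.3}$$

To *extend* a well is to attach good intervals to the outer ends of its buffers. The *union* of wells $(I,K_1,M,\omega_1)$ and $(M,K_2,J,\omega_2)$ is $(I,K_1MK_2,J,\omega_1t_M\omega_2)$. By (2.1) for $M$, its function is
$$F=f_1f_2-t_M^2g_1g_2,\qquad g_1:=g_1^R,\quad g_2:=g_2^L.\tag{2.4}$$

Finally, suppose that on an interval $f''\ne0$, $f$ has a critical point, and $f$ has the sign of $f''$ at both ends. The *roots* $z_1,z_2$ of $f$ are its two zeros if it has two. Otherwise they are its critical point taken twice. In both cases
$$|f(x)|\ge\tfrac12\inf|f''|\,|x-z_1||x-z_2|.\tag{2.5}$$

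## 3. The induction

### 3.1 Definitions

Let $A=10^6$, $\rho_0=\lambda^{-1/A^3}$ and $\ell_0=0$. Suppose that $\rho_{k-1}$ and real numbers $c_k^\pm$ are given. Put $\ell_k=A^6\log_\lambda(1/\rho_{k-1})$.

- Level $k$ is *double* if $\|c_k^++m\alpha-c_k^-\|\le\rho_{k-1}^{2A}$ for some $m=m_k$ with $|m|\le10\ell_k$. Then put $\rho_k=\rho_{k-1}^A$.
- Otherwise level $k$ is *simple*, and $\rho_k=\rho_{k-1}^{A^2}$.

Put $B_k=\rho_k^{-1/100}$ and $\varepsilon_k=\lambda^{-\ell_k}$. For $k\ge1$,
$$A\ell_k\le\ell_{k+1}\le A^2\ell_k,\qquad \rho_k^{A^5}\le\varepsilon_k\le\rho_{k+1}^{A^2},\qquad \lambda^{-1}\le\rho_1^A.\tag{3.1}$$
Since $\beta<\infty$, we have $\|j\alpha\|\ge e^{-C_\alpha|j|}$ for $j\neq0$. So for large $\lambda$,
$$\|j\alpha\|>100\rho_k\qquad(0<|j|\le100\ell_{k+1}).\tag{3.2}$$

At a simple level put $o_k^\pm=c_k^\pm$. At a double level let $o_k^+$ be the midpoint of the nearby points $c_k^+$ and $c_k^--m\alpha$ of $\mathbb T$, and put $o_k^-=o_k^++m\alpha$. Let $X_k^\pm$ be the closed $10\rho_k$-neighbourhood of $o_k^\pm$.

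We shall construct wells $W_k^\pm$ on $X_k^\pm$, with supports $\Lambda_k^\pm$. At a simple level each has one *marked* site, $0$. At a double level $W_k^+$ has marked sites $0$ and $m$, and $W_k^-$ is the same well with the origin moved to $m$.

At a phase $x$ we use the following terms.

- A site $j$ is *$k$-singular*, of sign $\pm$, if $\|x+j\alpha-c_k^\pm\|\le\rho_k$. Then $j+\Lambda_k^\pm$ is a *$k$-block*.
- A site is *$k$-free* if it lies in no $i$-block with $1\le i<k$.
- An interval is *$k$-regular* if it has $k$-free endpoints and no $k$-singular site.
- A site $j$ is *$i$-covered* if $\|x+j'\alpha-c_i^\pm\|\le2\rho_i$ for some sign and some $j'$ with $|j'-j|\le20\ell_i$.
- A site is *$k$-safe* if it is not $i$-covered for any $1\le i<k$.

We will have $\Lambda_i^\pm\subset[-13\ell_i,13\ell_i]$. Hence a site that is $k$-safe at $x$ is $k$-free, along with its two neighbours, at all phases within $20\rho_k$ of $x$.

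**Lemma 2.** Let $q_h\le n<q_{h+1}$ and $i_0\ge1$. Among $n$ consecutive sites, the number that are $i$-covered for some $i_0\le i<k$ is at most
$$200\ell_{k-1}+Cn\Big(\ell_{i_0}\rho_{i_0}+\frac{\log(8q_{h+1})}{q_h\log\lambda}\Big).$$
In particular, at most $200\ell_{k-1}+n/100$ of them are not $k$-safe. Any $300\ell_{k-1}+1$ consecutive sites include a $k$-safe one.

*Proof.* Any $q_h$ consecutive orbit points are $1/(2q_h)$-separated. So in $n$ steps an arc of length $4\rho_i$ is visited at most $2n/q_h+16n\rho_i$ times. It is visited at most once if $\rho_i<1/(8q_{h+1})$. If the two arcs of level $i$ receive $V_i$ visits, at most $41\ell_i(V_i+1)$ sites are $i$-covered. Now sum over $i$, using the geometric growth of $\ell_i$ and $\ell_i\le A^5\log_\lambda(1/\rho_i)$. The last assertions follow because $\sup_h q_h^{-1}\log(8q_{h+1})<\infty$. ∎

Let $\chi_k(x)=\lfloor x-c_k^-\rfloor-\lfloor x-c_k^+\rfloor$. This periodic function jumps up at $c_k^-$, jumps down at $c_k^+$, and has mean $c_k^+-c_k^-$.

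**Proposition 3.** The points and wells can be chosen so that the following hold for all $k\ge1$. Properties (W1)–(W3) hold throughout $X_k^\pm$.

**(R)** A $k$-regular interval $I$ with $p$ $k$-free sites is good, and
$$\tfrac43|t_I|_*\le\lambda^{-0.9p},\qquad \nu_I(x)=\sum_{j\in I}\chi_k(x+j\alpha).$$

**(W1)** The core contains the marked sites. The endpoints of $\Lambda_k^\pm$ are $k$-safe at $o_k^\pm$, and each lies at distance between $2\ell_k$ and $3\ell_k$ from the nearest marked site. Both buffers have $|t|_*\le\varepsilon_k$. At a simple level, $|K|\le\ell_k/1000$.

**(W2)** $|\omega|\ge\lambda^{-2|K|}$, $|\omega|_*\le1$ and $|\omega T_K|_*\le B_k$.

**(W3)** At a simple level, $|f'|\ge1/B_k$ and $c_{k+1}^\pm$ is the zero of $f$. At a double level, the function of $W_k^+$ has $|f''|\ge1/B_k$, and its roots are $c_{k+1}^+$ and $c_{k+1}^--m\alpha$. In both cases $|c_{k+1}^\pm-c_k^\pm|\le\rho_k^{3/2}$.

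**(S)** If $v$ is even, then $c_k^++c_k^-\in\mathbb Z$, and the reflection $(x,j)\mapsto(-x,-j)$ exchanges $W_k^+$ and $W_k^-$.

### 3.2 Proof of Proposition 3

**Start.** Let $s_0$ be the point of $v(\mathbb T)$ nearest to $s$. Let $[c_1^-,c_1^+]$ be a lift of the arc $\{v\le s_0\}$, with $v(c_1^\pm)=s_0$. Its length may be $0$ or $1$. The cosine-type condition gives
$$|s-v(x)|\ge c_v\|x-c_1^+\|\,\|x-c_1^-\|.$$
A single site that is not $1$-singular therefore has $|t|_*=O(\lambda^{-1}\rho_1^{-6})\le\frac34\lambda^{-0.9}$ and $\nu=\chi_1$. Lemma 1 gives (R) for $k=1$.

Define the level $0$ wells as $(\emptyset,\{0\},\emptyset,1/\lambda)$. They have $f=s-v$ and $g^L=g^R=1/\lambda$, and they satisfy (W2). Fix a small constant $c_*=c_*(\alpha,v)>0$. Call level $0$ double, with $m_0=0$, if $\|c_1^+-c_1^-\|\le c_*$, and simple otherwise. The statements about $f$ in (W3) then hold on neighbourhoods of $c_1^\pm$ of size independent of $\lambda$.

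**Two consequences of (W1) and (W2).** First, extending a level $k$ well changes its function by at most $2B_k\varepsilon_k^2$, by Lemma 1. In a union of two extended level $k$ wells, $|t_M^2g_1g_2|_*\le\varepsilon_k^2B_k^2$. For $k=0$ the two bounds are $\lambda^{-1}$ and $\lambda^{-2}$. In all cases,
$$|f_{\rm extended}-f|_*\le\rho_{k+1}^{100},\qquad |t_M^2g_1g_2|_*\le\rho_{k+1}^{100}.\tag{3.3}$$

Second, distinct $k$-blocks are disjoint and nonadjacent. For equal signs this follows from (3.2). For opposite signs at a simple level, the singular sites are more than $10\ell_k$ apart. At a double level, (3.2) shows that singular sites $j_+,j_-$ of opposite signs satisfy either $j_-=j_++m$, which gives the same block, or $|j_--j_+-m|>100\ell_k$. Hence the two sites adjacent to a $k$-block are $(k+1)$-free.

**Construction of the level $k$ wells.** Assume (R) at level $k$, and that the level $k-1$ wells exist. Choose the endpoints in (W1) by Lemma 2.

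Let $x\in X_k^\pm$. By (3.2) and the definition of the level type, only marked sites of $\Lambda_k^\pm$ can be $k$-singular. Each marked site carries a level $k-1$ well, whose support is a $(k-1)$-block if $k\ge2$. Removing these supports from $\Lambda_k^\pm$ leaves $k$-regular intervals, and we use them to extend the old wells. Each of the two outer intervals has at least $1.9\ell_k$ $k$-free sites. So the new buffers have $|t|_*\le\varepsilon_k$.

*Level $k$ simple.* Let $W_k^\pm$ be this extension of $W_{k-1}^\pm$. Its core has at most $26\ell_{k-1}+1$ sites.

If level $k-1$ is double, its roots are more than $\rho_k^{2/A}$ apart. They are therefore zeros, at which $|f'|\ge\rho_k^{2/A}/(2B_{k-1})$. So for either type of level $k-1$, the old function vanishes at $c_k^\pm$ and has $|f'|\ge2/B_k$ on $X_k^\pm$. Now (3.3) gives (W3).

*Level $k$ double.* Write $o=o_k^+$. There are two cases.

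If level $k-1$ is double, then $m_k=m_{k-1}$. This follows from (3.2), or from the choice of $c_*$ when $k=1$. Let $W_k^+$ be the extension of $W_{k-1}^+$. The old roots, and hence the old critical point, lie within $\rho_k^2$ of $o$.

If level $k-1$ is simple, the old wells at $0$ and $m$ have disjoint supports. Let $W_k^+$ be the union of their extensions. Then (W2) holds, since $|t_M|\ge\lambda^{-2|M|}$, $|t_MT_M|_*\le3$ and $3B_{k-1}^2\le B_k$. In (2.4) we have
$$|f_i(x)|\le2B_{k-1}(|x-o|+\rho_k^2),\qquad |f_i'|\ge1/(2B_{k-1}).$$
So the term $2f_1'f_2'$ dominates the second derivative.

In both cases (3.3) shows that the new function satisfies
$$|f''|\ge1/B_k,\qquad |f'(o)|\le\rho_k^{1.8},\qquad \operatorname{sgn}(f'')f(o)\ge-\rho_k^{3.8}.$$
By Taylor's formula it has roots within $\rho_k^{1.7}$ of $o$. This gives (W3) for either labelling of the roots.

**Labelling the roots.** We arrange that for $x\in X_k^\pm$, other than the zeros or roots,
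$$\nu_{\Lambda_k^\pm}(x)=\sum_{j\in\Lambda_k^\pm}\chi_{k+1}(x+j\alpha).\tag{3.4}$$
At both ends of $X_k^\pm$ the support is $k$-regular, and $\chi_{k+1}=\chi_k$ at nonsingular sites. So (3.4) holds there. Both sides are locally constant away from the roots.

It remains to treat the interval between two distinct zeros at a double level. Eigenvalues of $H_\Lambda$ are simple and $P_\Lambda$ changes sign. So on that interval the left side differs from its outer value by $+1$ or $-1$. The two labellings give these two possibilities on the right side. We choose the matching one.

**Proof of (R) at level $k+1$.** A $(k+1)$-regular interval is a concatenation of $k$-regular intervals and $k$-blocks. On each such block, (W3) and (2.5) give $|f|\ge\rho_{k+1}^2/(2B_k)$, so $|1/f|_*\le\rho_{k+1}^{-7}$. By (2.3) and (3.1),
$$|l_\Lambda|_*+|t_\Lambda|_*\le|l_I|_*+2\varepsilon_kB_k\rho_{k+1}^{-7}|t_I|_*\le\tfrac12 .$$
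The same holds for $r_\Lambda$, so the block is good. Lemma 1 and (3.4) now give (R).

**Symmetry.** Let $v$ be even. Then $c_1^++c_1^-\in\mathbb Z$. Inductively, $o_k^-=-o_k^+$ in $\mathbb T$, and $j$ is $k$-safe at $x$ exactly when $-j$ is $k$-safe at $-x$. At a simple level choose $\Lambda_k^-=-\Lambda_k^+$. At a double level choose $\Lambda_k^+=[a,m-a]$. The wells are then mirror images, so $c_{k+1}^++c_{k+1}^-\in\mathbb Z$ for either labelling. ∎

### 3.3 Consequences

The limits $c^\pm=\lim c_k^\pm$ exist, and $|c^\pm-c_k^\pm|\le2\rho_k^{3/2}$. We claim that
$$N(E)=c^+-c^-,\qquad \tfrac12\log\lambda\le L\le2\log\lambda.\tag{3.5}$$

Take a long interval with $(k+1)$-safe endpoints and remove its $k$-blocks. The removed sites have asymptotic density $O(\ell_k\rho_k)$, and what remains is a union of $k$-regular intervals. Interlacing, (R) and equidistribution give $N(E)=c_k^+-c_k^-+O(\ell_k\rho_k)$. Let $k\to\infty$.

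Outside a set of phases of measure $4\ell_k\rho_k$, the interval $[1,\ell_k]$ has no $k$-singular site. It becomes $k$-regular after removing at most $300\ell_{k-1}$ sites from each end. By (R) and Lemma 2, $\|T_{[1,\ell_k]}\|\ge\lambda^{\ell_k/2}$ at these phases. This proves the lower bound for $L$. The upper bound is trivial.

## 4. Regular intervals grow at the Lyapunov rate

From now on fix $\eta\in(\beta,\beta+1]$. Since $\lambda$ is large, $\eta/L$ is smaller than any absolute constant we need.

**Lemma 4.** For $n\ge n_0(E,\eta)$, every $k$ and every phase, each $k$-regular interval $I$ with $|I|\le n$ satisfies
$$\log|P_I|\ge L|I|-C\eta n-400L\ell_{k-1}.$$

*Proof.* Put $\sigma=\eta/L$ and choose $i_0$ with $\ell_{i_0}\rho_{i_0}\le\sigma$. By the Furstenberg–Kesten theorem, for a large integer $D\gg\ell_{i_0}/\sigma$ the open set
$$\Omega=\{x:\|T_{[0,D)}(x)\|>e^{(L-\eta)D}\}$$
has measure greater than $1-\sigma$.

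Discard $j\in I$ if $x+j\alpha\notin\Omega$, or $j+2D\notin I$, or one of $j,j+D$ is $i$-covered for some $i_0\le i<k$. By unique ergodicity and Lemma 2, at most $C\sigma n+400\ell_{k-1}$ sites are discarded when $n$ is large. Choose a residue class modulo $D$ containing at least a fraction $1/D$ of the retained sites.

Let $j^*$ be the first $i_0$-safe site at or after $j$, so that $j^*-j\le\ell_{i_0}$. For retained $j$, the sites $j^*$, $(j+D)^*$ and their neighbours are $k$-free. So the disjoint intervals $I_j=[j^*,(j+D)^*)$, for retained $j$ in our class, are $k$-regular. So are the components of their complement in $I$.

By (2.1), $|P_{I_j}|\ge\|T_{I_j}\|/3$. Hence
$$\tfrac34|P_{I_j}|\ge\tfrac14e^{(L-\eta)D}\lambda^{-4\ell_{i_0}}\ge e^{(L-2\eta)D}.$$
On good intervals $\frac34|P|$ is at least $1$, and it is supermultiplicative by Lemma 1. Multiplying over the pieces proves the lemma. ∎

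## 5. The profile of a solution

Let $u$ be a tempered solution at phase $\theta$, with $\Phi(0)=1$. Let $y=N(E)$, or $y=2\theta$ in the even version. Thus $\delta=\delta(y)$.

For large $n$, write $a\lesssim b$ if $a\le e^{C\eta n}b$, and $a\approx b$ if $a\lesssim b\lesssim a$. For $|I|,|j|\le Cn$, Furman's bound and temperedness give
$$|P_I|\lesssim e^{L|I|},\qquad e^{-L|j|}\lesssim\Phi(j)\lesssim1.\tag{5.1}$$
Call $j$ *central* if $e^{L|j|}\lesssim1$. Then $|j|\le n/100$ and $\Phi(j)\approx1$.

### 5.1 At most two peaks

Put $S=A^6$. Let $k(n)$ be the least $k$ with $\rho_k\le e^{-10S^3\eta n}$, and let $k$ be $k(n)$ or $k(n)+1$. By (3.1), the numbers $\rho_k,B_k,\varepsilon_k$ are all $\approx1$, and $\ell_k\le n/10^4$. By Lemma 4, $k$-regular intervals of length at most $Cn$ satisfy $|P_I|\approx e^{L|I|}$.

Since $\eta>\beta$,
$$\|j\alpha\|>100\rho_k\qquad(0<|j|\le4S^3n).\tag{5.2}$$
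So at phase $\theta$ there is at most one $k$-singular site of each sign in $[-2S^3n,2S^3n]$. Choose $n'\in\{n,Sn,S^2n\}$ such that none of them satisfies $n'<|j|\le Sn'$. Choose $\Lambda=[a,b]$ with $k$-safe endpoints and $-a,b\in[Sn'/3,2Sn'/3]$.

At most two $k$-blocks meet $\Lambda$. Pick a singular site $j_i\in[-n',n']$ in each and put $h_i=\Phi(j_i)$. Then $\Phi\approx h_i$ throughout that block. Applying (2.2) to the complementary regular intervals gives
$$\Phi(j)\lesssim\sum_ih_ie^{-L|j-j_i|}\qquad(|j|\le n').\tag{5.3}$$
Here the terms from the ends of $\Lambda$ are $\lesssim e^{-LSn'/4}$, and have been absorbed using the lower bound in (5.1). Taking $j=0$ shows that there is at least one block, and that some $j_i$ is central.

### 5.2 The ratio of two peaks

Suppose there are two blocks. By (5.2), level $k$ is simple and the two sites have opposite signs. Denote them by $j_1<j_2$, or by $j_\pm$ according to sign. Put
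$$m=j_2-j_1,\qquad R=\max(h_1/h_2,h_2/h_1),\qquad d=\|y+p\alpha\|,$$
where $p=j_--j_+$ if $y=N(E)$, and $p=j_++j_-$ if $y=2\theta$.

**Proposition 5.** $R\approx1+d\,e^{Lm}$.

*Proof.* Let $X=[\theta-3\rho_k,\theta+3\rho_k]$ and $\xi=\lambda^{-100n'}$. By (5.2), the three complementary intervals are $k$-regular at every $x\in X$. Use them to extend the two wells. Then $\Lambda=IK_1MK_2J$, with $K_i=[a_i,b_i]$. Let $F$ be the function (2.4) of the union. Put $\tau=|t_M(\theta)|\approx e^{-Lm}\ge\lambda^{-4n'}$.

Each $f_i$ has a zero within $2\rho_k$ of $\theta$. By (W3) and (3.3),
$$F''=2f_1'f_2'\,(1+O(\rho_k^{0.9})).\tag{5.4}$$
Thus $|F''|\approx1$ on $X$. Also, $F$ has the sign of $F''$ at both ends of $X$, and it has a critical point $x_c\in X$. Formula (2.2) at the sites $0$ and $-1$ gives $|P_\Lambda(\theta)|\lesssim e^{L|\Lambda|-LSn'/3}$. Hence $|F(\theta)|\le\xi$.

*Step 1.* We show that
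$$|F'(\theta)|+\sqrt\xi\approx d+\sqrt\xi.\tag{5.5}$$

First let $y=N(E)$. By (3.5), the points $x_\pm=c^\pm-j_\pm\alpha\in X$ are at distance $d$. Let $k'$ be the least index with $\rho_{k'}\le\xi$. Then $k'>k$ and $\ell_{k'-1}\le100A^5n'$.

At $x\in X$, blocks of levels in $[k,k')$ come from $k$-singular sites. These are $j_\pm$ or lie outside $[-2S^3n,2S^3n]$. So such blocks miss $a$ and $b$. Hence $\Lambda$ is $k'$-regular whenever $|x-x_\pm|>2\xi$ for both signs.

The sign of $P_\Lambda$ is $(-1)^{|\Lambda|-\nu_\Lambda}$, and $F$ is $P_\Lambda$ times a continuous nonvanishing factor. By (R), at these $x$ the function $\tilde F=\operatorname{sgn}(F'')F$ has the sign of $(x-x_+)(x-x_-)$. So the interval $\{\tilde F<0\}$ has length $d+O(\xi)$.

Let $\mu=\max(-\tilde F(x_c),0)$. The same interval has length $\approx\sqrt\mu$. Moreover
$$|F'(\theta)|^2\approx\tilde F(\theta)-\tilde F(x_c)=\mu+O(\xi).$$
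This proves (5.5).

Now let $v$ be even and $y=2\theta$. By (S), $d\le2\rho_k$. Let $x_*$ satisfy $2x_*+p\alpha\in\mathbb Z$ and $|x_*-\theta|=d/2$. We may choose $a$ to be $k$-safe at $x_*$, and $b=p-a$. The reflection $(x,j)\mapsto(2x_*-x,p-j)$ exchanges the two wells, so $x_c=x_*$. Hence $|F'(\theta)|\approx d$.

*Step 2.* We work at $x=\theta$. Since $\tau h_i\gtrsim\lambda^{-6n'}$, errors $O(\xi)$ are negligible below.

By (2.2) on $I$ we have $|u(a_1-1)|\le|u(a_1)|+\xi$. So $|u(a_1)|\approx h_1$, and likewise $|u(b_2)|\approx h_2$. By (2.2) on $IK_1M$ and on $MK_2J$,
$$f_1u(a_1)=\omega_1t_Mu(a_2)+O(\xi),\qquad f_2u(b_2)=\omega_2t_Mu(b_1)+O(\xi),$$
where $|\omega_i|\approx1$. Therefore
$$|f_1|\lesssim\tau h_2/h_1,\qquad |f_2|\lesssim\tau h_1/h_2.\tag{5.6}$$

Suppose $h_1\ge h_2$; the other case is symmetric. From $u(b_1+1)=l_Mu(b_1)+t_Mu(a_2)$ we get $h_1\lesssim|u(b_1)|+h_2$. Hence $\tau R\lesssim|f_2|+\tau$, and so $|f_2|+\tau\approx\tau R$.

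In the formula $F'=f_1'f_2+f_1f_2'-(t_M^2g_1g_2)'$, the last two terms are $\lesssim\tau$, and $|f_1'|\approx1$. Thus $|F'(\theta)|+\tau\approx\tau R$. Combine this with (5.5). ∎

**Lemma 6.** There is an absolute $C_1$ with the following property. If $C_1\eta\le\delta'<\delta$, then for infinitely many even $n$ there are two blocks at level $k=k(n)$. One $j_i$ is central, the other differs from $n/2$ or $-n/2$ by a central integer, and $d\le e^{-\delta'n/2}$. In particular $e^{Lm}\approx e^{Ln/2}$ and $m\ge n/3$.

*Proof.* Take a large $|p|$ with $\|y+p\alpha\|\le e^{-\delta'|p|}$, and put $n=2|p|$. If $C_1$ is large, then $\|y+p\alpha\|\le\rho_k/2$.

Section 5.1 at level $k+1$ gives a central site $j$ with $\|\theta+j\alpha-c^\pm\|\le2\rho_{k+1}$ for one of the signs. Put $j'=j\pm p$ if $y=N(E)$, and $j'=p-j$ if $y=2\theta$. By (3.5) or (S), the sites $j$ and $j'$ are $k$-singular with opposite signs. They lie in $[-n,n]$ and are at least $n/3$ apart, so they belong to different blocks. ∎

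### 5.3 Proof of (a)

*Lower bound.* We may assume $\delta<L$. Let $n$ be large and $k=k(n)$. If there is one block, (5.3) gives $\Phi(\pm n)\lesssim e^{-Ln}$.

Suppose there are two. One site is central, so $|p|-m$ is central. If $|p|$ exceeds a constant depending on $y$ and $\eta$, then $d\ge e^{-(\delta+\eta)|p|}\gtrsim e^{-\delta m}$. Otherwise $e^{Lm}\lesssim1$. In both cases Proposition 5 gives $R\gtrsim e^{(L-\delta)m}$.

Let $j_*$ be the site with the larger $h_i$. By (5.3),
$$\Phi(j)\lesssim e^{-(L-\delta)|j-j_*|}\qquad(|j|\le n').$$
Taking $j=0$ gives $e^{(L-\delta)|j_*|}\lesssim1$. Hence $\Phi(\pm n)\lesssim e^{-(L-\delta)n}$, and so $\gamma(u)\ge L-\delta-C\eta$.

*Upper bound.* Furman's bound gives $\gamma(u)\le L$, which suffices if $\delta\le C_1\eta$. Otherwise take $\delta'$ and $n$ from Lemma 6. By Proposition 5,
$$\max_\pm\Phi(\pm n/2)\gtrsim1/R\gtrsim e^{-\max(L-\delta',0)\,n/2}.$$
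Hence $\gamma(u)\le\max(L-\delta',0)+C\eta$. Let $\delta'\uparrow\delta$, and then let $\eta\downarrow\beta$ in both bounds. ∎

## 6. Slopes and the proofs of (b) and (c)

At a simple level $k\ge1$, let $\kappa_k^\pm$ be the value of $\dot f/f'$ at the zero $c_{k+1}^\pm$. The eigenvalue branch of $H_{\Lambda_k^\pm}/\lambda$ that passes through $s$ at this point has slope $-1/\kappa_k^\pm$. This slope is at most $\|v'\|_\infty$ in modulus, and (3.4) determines its sign. Thus
$$\kappa_k^+<0<\kappa_k^-,\qquad 1/\|v'\|_\infty\le|\kappa_k^\pm|\le B_k^2.$$
By (W2), (W3) and (3.3), every extension of $W_k^\pm$ satisfies
$$\dot f/f'=\kappa_k^\pm+O(\rho_k^{0.9})\tag{6.1}$$
at all points of $X_k^\pm$ where it is defined.

### 6.1 Proof of (c)

Suppose AL fails at $\theta$. By Schnol's theorem, some $E\in\Sigma$ has a solution with $\gamma(u)=0$. By (a), Lemma 6 applies with $y=N(E)$ and $\delta'=L-C\eta$.

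For infinitely many $n$ we get $R\lesssim1$, and (5.6) gives $|f_i(\theta)|\lesssim e^{-Ln/2}$. So the zeros of $f_1$ and $f_2$ are at distance less than $w=\lambda^{-n/5}$ from $\theta$.

Let $E_1(x)$ and $E_2(x)$ be the eigenvalue branches of $H_{IK_1M}(x)$ and $H_{MK_2J}(x)$ that equal $E$ at these zeros. Each meets $E$ only once in $X$, and by (6.1) they cross it in opposite directions. Put $\varrho=e^{-10A^2S^3\eta n}\le\rho_k$. Then $E_1-E_2$ has a zero within $w$ of $\theta$, and none at a distance in $(w,\varrho]$.

Fix the pair of branches. Two phases with this property that are within $\varrho/2$ of each other are within $2w$ of each other. So all such phases are covered by $C/\varrho$ intervals of length $2w$.

There are at most $(Cn)^6$ pairs of branches, and these covers do not depend on $E$. Each exceptional phase is covered for infinitely many $n$. The series $\sum_n n^6\varrho^{-1}w^t$ converges for $t>C\eta/\log\lambda$. Letting $\eta\downarrow\beta$ proves (c). ∎

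### 6.2 The two slopes stay comparable

For (b) we must compare the masses of two peaks up to a constant factor. Without symmetry this requires a bound on $\kappa_k^+/\kappa_k^-$.

Let $k\ge1$ be a simple level, and write $\rho,\varepsilon,B$ for $\rho_k,\varepsilon_k,B_k$. Consider a union of extended translates of $W_k^+$ and $W_k^-$, with support $[a,b]=IK_1MK_2J$ and $K_i=[a_i,b_i]$. Let $\kappa_1,\kappa_2$ be the corresponding numbers $\kappa_k^\pm$. Put
$$\zeta_i=f_i/f_i',\qquad Z=|\zeta_1|+|\zeta_2|.$$

We have $g_1=\omega_1t_IP_{[a,b_1-1]}$. When this is nonzero, $\phi_1=f_1/g_1$ is the Schur complement of $E-H_{IK_1M}$ at the site $b_1$. That is, there is a vector $w_1$ with
$$w_1(b_1)=1,\qquad (E-H_{IK_1M})w_1=\phi_1\mathbf 1_{\{b_1\}},\qquad \partial_E\phi_1=\|w_1\|_2^2 .$$
Define $\phi_2=f_2/g_2$ and $w_2$ in the same way on $MK_2J$, at the site $a_2$.

**Lemma 7.**

(i) If $|f_1|,|f_2|\le\varepsilon^{1/2}$, then $|g_i|\ge\varepsilon^{1/100}$ and $\dot f_i/g_i=\lambda\|w_i\|_2^2+O(\varepsilon^{1/3})>0$.

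(ii) If $|F|\le\frac12t_M^2|g_1g_2|$, then
$$\frac{F'}{f_1'f_2'}=\zeta_1+\zeta_2+O(\rho^{0.8}Z),\qquad \Big|\frac{\dot F}{f_1'f_2'}\Big|=|\kappa_1\zeta_2|+|\kappa_2\zeta_1|+O(\rho^{0.8}Z).$$

*Proof.* (i) The vector $\omega_1T_{K_1}\binom1{r_I}=(f_1+l_Mg_1,\,g_1)^\top$ has norm at least $\lambda^{-4|K_1|}\ge\varepsilon^{1/250}$. This gives the bound on $g_1$, and $g_2$ is symmetric. Now use $\dot f_i/g_i=\dot\phi_i+f_i\dot g_i/g_i^2$.

(ii) Put $G=t_M^2g_1g_2$. We claim that the first derivatives of $G$ are $O(\varepsilon^{1/4}Z)$, and that either $\min|\zeta_i|\le\varepsilon^{1/4}Z$ or $\zeta_1\zeta_2<0$.

If $\max|f_i|>\varepsilon^{1/2}$, then $Z\ge\varepsilon^{1/2}/B$. The claim follows from $|G|_*\le\varepsilon^2B^2$ and $|f_1f_2|\le2\varepsilon^2B^2$.

Otherwise (i) applies. From $|f_1f_2|\ge|G|/2$ we get $|t_M|\le\varepsilon^{-1/50}Z$. The first derivatives of $G$ are $O(|t_M|\varepsilon B^2)$, as required. Also $f_1f_2$ has the sign of $g_1g_2$, which by (i) is the sign of $\dot f_1\dot f_2$. By (6.1) this is opposite to the sign of $f_1'f_2'$. So $\zeta_1\zeta_2<0$, and the claim holds.

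Now differentiate $F=f_1f_2-G$, and use (6.1) and $\kappa_1\kappa_2<0$. ∎

**Lemma 8.** The numbers $Q_k=\big|\log|\kappa_k^+/\kappa_k^-|\big|$ are bounded over the simple levels $k\ge1$.

*Proof.* It suffices to show that $Q_{k'}\le Q_k+\rho_k^{1/2}$ for consecutive simple levels $k<k'$. If $k'=k+1$, this follows from (6.1).

Otherwise $W_{k'-1}^+$ is a union of extended level $k$ wells. Its function $F$ has two distinct zeros $z,\tilde z$. Up to $O(\rho_{k'}^{0.9})$, the numbers $\kappa_{k'}^\pm$ are the values of $\dot F/F'$ at these zeros.

Between the zeros, (5.4) holds, the $f_i'$ are constant up to factors $1+O(\rho^{0.9})$, and $\zeta_i'=1+O(\rho^{0.9})$. Below, quantities without an argument are evaluated at $z$. We get
$$F'(z)=(z-\tilde z)f_1'f_2'\,(1+O(\rho^{0.9})),\qquad F'(\tilde z)=-F'(z)(1+O(\rho^{0.9})).$$
By Lemma 7(ii), $z-\tilde z=\zeta_1+\zeta_2+O(\rho^{0.8}Z)$. Consequently
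$$\zeta_1(\tilde z)=-\zeta_2+O(\rho^{0.8}Z),\qquad \zeta_2(\tilde z)=-\zeta_1+O(\rho^{0.8}Z).$$
Apply Lemma 7(ii) at both zeros. The ratio of the two values of $|\dot F/F'|$ is
$$\frac{|\kappa_1\zeta_2|+|\kappa_2\zeta_1|}{|\kappa_1\zeta_1|+|\kappa_2\zeta_2|}\,\big(1+O(\rho^{0.7})\big).$$
The fraction lies between $|\kappa_1/\kappa_2|$ and its reciprocal. ∎

### 6.3 Proof of (b)

Let $C_2$ be a large absolute constant and take $C_0\ge C_2$. Choose $\eta$ so close to $\beta$ that $\delta'=L+C_2\eta<\delta$. Suppose $u$ is a real $\ell^2$ solution with $\Phi(0)=1$.

Let $n\to\infty$ along the sequence from Lemma 6. We use the notation of Proposition 5, at $x=\theta$. The constants in $\lesssim$ do not depend on $C_2$.

We have $R\lesssim1$, so (5.6) gives $|f_i|\lesssim\tau\approx e^{-Ln/2}$. Hence Lemma 7(i) applies, and $|g_i|\approx1$. Since $|F|\le\xi$, Lemma 7(ii) applies too, and $|\zeta_1\zeta_2|\gtrsim\tau^2$.

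By (5.5), $|F'|\lesssim\tau e^{-C_2\eta n/2}$. For $C_2$ large this gives $\zeta_1+\zeta_2=o(Z)$. Thus
$$|\zeta_1/\zeta_2|\to1,\qquad |\zeta_i|\gtrsim\tau.\tag{6.2}$$

Since $|g_1|\approx1$, we have $|P_{[a,b_1-1]}|\approx e^{L|I|}$, and similarly on the right. Formula (2.2) therefore gives
$$\phi_1u(b_1)=t_Mu(a_2)+O(\xi),\qquad \phi_2u(a_2)=t_Mu(b_1)+O(\xi).$$
So $|\phi_1u(b_1)^2-\phi_2u(a_2)^2|\lesssim\xi$. By Lemma 7(i) and (6.1),
$$\lambda\|w_i\|_2^2=(1+o(1))\,\phi_i\kappa_i/\zeta_i.$$
Put $\mu_1=u(b_1)^2\|w_1\|_2^2$ and $\mu_2=u(a_2)^2\|w_2\|_2^2$. By (6.2) and Lemma 8, there is a constant $C'$ independent of $n$ with
$$\mu_1\le C'\mu_2+o(1),\qquad \mu_2\le C'\mu_1+o(1).\tag{6.3}$$

Now apply (2.2) on $[a,b_1-1]$ and on $M$. It gives $|w_1(j)|\lesssim e^{-L|j-j_1|}$, and
$$|u(j)-u(b_1)w_1(j)|\lesssim e^{-Ln/5}\qquad(|j-j_1|\le n/10).$$
The same holds at the second well. Hence
$$\mu_i=\sum_{|j-j_i|\le n/10}u(j)^2+o(1).$$
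For the central site this sum is at least $\Phi(0)^2=1$. For the other site it tends to $0$, because $u\in\ell^2$. This contradicts (6.3), and the Theorem is proved. ∎
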